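\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\diam}{{\rm diam}}
\newcommand{\syst}{{\rm syst}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\bm{s}}
\newcommand{\ff}{\bm{f}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\begin{document}

\title[Diameter and Systole of Random Zero Sets]{Universal Laws for the Diameter and the Systole of the Zero Sets of Systems of Gaussian Random Holomorphic Sections}
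\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the intrinsic metric of the common zero set of $r$ Gaussian random holomorphic sections of degree $d$ on an $n$-dimensional projective manifold $M$, where $r<n$. As $d\to\infty$, distances measured inside the zero set converge uniformly, in probability, to $\kappa_{n,r}$ times the distances in $M$. The constant $\kappa_{n,r}>1$ depends only on $n$ and $r$. In particular, the diameter converges to $\kappa_{n,r}\,\diam(M)$.

We then prove that when the zero set is a curve, its systole multiplied by $d^{(n+2)/4}$ converges to an explicit Weibull law. These results answer, in the limit of large degree, the question of Ancona and Gayet about the laws of the diameter and the systole.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact connected complex manifold of dimension $k$ and let $(L,h)$ be a positive Hermitian line bundle on $X$. We give $X$ the K\"ahler metric $\omega=-\frac i2\partial\bar\partial\log|e|_h^2$, where $e$ is a local holomorphic frame of $L$. A {\em Gaussian random section of degree $d$} is
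\begin{equation}\label{SECTION}
s:=\sum_j a_jS_j,
\end{equation}
where $(S_j)$ is an $L^2$-orthonormal basis of $H^0(X,L^d)$ and the $a_j$ are independent standard complex Gaussians. For the hyperplane bundle on $\CP^k$, with the Fubini--Study metric of diameter $\pi/2$, this is the $SU(k+1)$-invariant ensemble of polynomials of degree $d$.

Fix a compact connected complex submanifold $M\subset X$ of dimension $n\geq2$, possibly $X$ itself, and an integer $1\leq r<n$. Given a system $\bs=(s_1,\dots,s_r)$ of independent copies of (\ref{SECTION}), let
\begin{equation*}
Z_d:=\{x\in M\,:\,\bs(x)=0\}.
\end{equation*}
For large $d$ this is almost surely a connected complex manifold of dimension $n-r$, whose diffeomorphism type does not depend on $\bs$. The metric that it inherits from $M$ does depend on $\bs$. We write $\dist_{Z_d}(p,q)$ for the length of a shortest path in $Z_d$ from $p$ to $q$, and $\diam(Z_d)$ for the largest such length. The {\em systole} $\syst(Z_d)$ is the length of a shortest non-contractible loop.

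The local model for $Z_d$ is the zero set of the system of Gaussian analytic functions
\begin{equation}\label{GAF}
\ff=(f_1,\dots,f_r):\C^n\to\C^r,\qquad f_i(z):=\sum_{\alpha}\frac{a_{i,\alpha}\,z^\alpha}{\sqrt{\alpha!}},
\end{equation}
again with independent standard complex Gaussian coefficients. The law of this zero set is invariant under the holomorphic isometries of $\C^n$.

Ancona and Gayet \cite[end of Section 1]{AG1} ask for the laws of $\diam(Z_d)$ and $\syst(Z_d)$. We find the limit of each as $d\to\infty$. The result for the diameter comes from a description of the whole distance function.

\begin{thm}\label{THM:METRIC}
There is a constant $\kappa_{n,r}\in(1,\infty)$, depending only on $n$ and $r$, such that
\begin{equation}\label{EQN:METRIC}
\sup_{x\in M}\dist_M(x,Z_d)+\sup_{p,q\in Z_d}\big|\dist_{Z_d}(p,q)-\kappa_{n,r}\,\dist_M(p,q)\big|\longrightarrow0
\end{equation}
in probability as $d\to\infty$. Thus $Z_d$ converges in probability to $(M,\kappa_{n,r}\,\dist_M)$ in the Gromov--Hausdorff sense.
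\end{thm}

\begin{cor}\label{COR:DIAM}
We have $\diam(Z_d)\to\kappa_{n,r}\,\diam(M)$ in probability. If $n-r\geq2$ and $M$ is not simply connected, then also $\syst(Z_d)\to\kappa_{n,r}\,\syst(M)$ in probability.
\end{cor}

If $n-r\geq2$ and $M$ is simply connected, then so is $Z_d$. The remaining case is that of curves, where the systole tends to zero and stays random after rescaling. Let $\cL(a_1,a_2)$ be the perimeter of the ellipse with semi-axes $a_1$ and $a_2$, let $\deg M:=\int_Mc_1(L)^n$, and put
\begin{equation}\label{BETA}
\beta:=5\int_0^1\frac{v\,(1-v^2)^2}{\cL\big((1+v)^{1/4},(1-v)^{1/4}\big)^4}\,dv .
\end{equation}

\begin{thm}\label{THM:SYSTOLE}
Suppose that $r=n-1$. For every $t>0$,
\begin{equation*}
\lim_{d\to\infty}\Pr\Big(d^{\frac{n+2}4}\,\syst(Z_d)>t\Big)=e^{-\mu t^4},\qquad\mbox{where}\qquad\mu:=\frac{n(n^2-1)}2\,\beta\,\deg M .
\end{equation*}
\end{thm}

For example, a random curve of degree $d$ in $\CP^2$ has area $\pi d$, its diameter tends to $\frac\pi2\kappa_{2,1}$, and its systole exceeds $t/d$ with probability tending to $e^{-3\beta t^4}$.

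The best earlier estimates known to us are the following. Ancona and Gayet \cite{AG1} proved the deterministic bound $\diam(Z_d)\leq Cd^{3r}$, building on work of Feng and Schumacher \cite{FS}. No deterministic bound can be independent of $d$, by Bogomolov's examples of plane curves \cite{Bog}. For random plane curves, it is shown in \cite{AG1} that the systole is at least $d^{-4}$ with probability tending to one, and Gayet \cite{Gayet} showed that it is at most $d^{-1/2}$ with probability bounded below. The bounds of \cite{AG1} are applied to the Cheeger constant in \cite{AG2}. These questions are modeled on Mirzakhani's study of random hyperbolic surfaces \cite{Mir}, for which the limiting law of the systole is due to Mirzakhani and Petri \cite{MP}. A zero-dimensional relative of Theorem \ref{THM:SYSTOLE}, concerning the smallest distance between zeros on a Riemann surface, was studied by Feng and Yao \cite{FY}.

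Our starting point is the universality argument of Bleher, Homma, and Roeder \cite{BHR}, which follows Bleher, Shiffman, and Zelditch \cite{BSZ}. At the scale $d^{-1/2}$, the covariances of the ensemble restricted to $M$ converge to those of (\ref{GAF}). Since the limiting covariance matrices at distinct points are positive definite, one can pass to the limit in the multi-point Kac--Rice formula. We apply this argument to the points where the system is almost singular. Each of them creates a thin neck in $Z_d$, whose waist is nearly an ellipse, and Theorem \ref{THM:SYSTOLE} follows from the factorization of their correlation functions. The same scaling limit gives $\kappa_{n,r}$, which is the rate of growth of distances in the zero set of (\ref{GAF}). Here one must first show that nearby sheets of the zero set are joined by short paths, and one must then control $\sqrt d$ consecutive windows of the scaling limit.

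Several other ideas are borrowed. We connect nearby sheets with a local form of Bott's proof of the Lefschetz theorem \cite{Bott}, under a quantitative transversality assumption of the type used by Donaldson \cite{Don}. Volumes are bounded by Offord's method, as presented by Sodin \cite{Sodin}. Subadditivity and counting of paths are standard in first-passage percolation; see \cite{ADH}, and \cite{LW} for random Riemannian metrics. Decoupling by truncation of a white noise is used by Muirhead and Vanneuville \cite{MV}. The Kac--Rice formula for critical points of holomorphic sections was developed by Douglas, Shiffman, and Zelditch \cite{DSZ}.

We do not treat the homological systoles or the auxiliary vector bundles that also appear in \cite{AG1}. Our methods leave the following open.

\begin{question}
What is the value of $\kappa_{n,r}$, and how large are the fluctuations of $\diam(Z_d)$ about its limit?
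\end{question}

Section \ref{SEC:LOCAL} sets up the scaling limit, and Section \ref{SEC:MOMENTS} bounds the moments of intrinsic distances. The two halves of Theorem \ref{THM:METRIC} are proved in Sections \ref{SEC:UPPER} and \ref{SEC:LOWER}. Section \ref{SEC:NECKS} reduces Theorem \ref{THM:SYSTOLE} to a count of critical points, which is carried out in Section \ref{SEC:KR}. Appendix \ref{APP:CONN} proves the connectedness lemma and Appendix \ref{APP:BETA} computes the constant $\beta$.

\vspace{0.1in}
\noindent{\bf Notation:} For a linear map $G$ with values in $\C^r$, we let $\sigma(G):=\min_{|\xi|=1}|\sum_i\xi_iG_i|$, which is positive exactly when $G$ is onto. The $L^\nu$ norm of a random variable is $\|\cdot\|_\nu$. Constants $c,C>0$ may depend on $X,L,h,M,r$ and on parameters that have been fixed, but never on $d$ or on a base point. The degree $d$ is always assumed large.

\section{Rescaling and Local Coordinates}\label{SEC:LOCAL}

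From now on we multiply the metric of $X$ by $d$, so that all lengths are multiplied by $\sqrt d$. We write $\dist$ and $B(x,\rho)$ for the resulting distance and balls in $M$, and $\dist_0=\dist/\sqrt d$ for the original distance. We abbreviate $Z_d$ to $Z$ and $\kappa_{n,r}$ to $\kappa$. A ball of radius $\rho\leq4\,\diam(M)$ has volume between $c\rho^{2n}$ and $C\rho^{2n}$.

Let $\Pi$ be the orthogonal projection onto $H^0(X,L^d)$. Its kernel with respect to the new volume form satisfies
\begin{equation}\label{BERGMAN}
\Pi(x,x)=\pi^{-k}\big(1+O(1/d)\big)\qquad\mbox{and}\qquad|\Pi(x,y)|\leq Ce^{-c\,\dist_X(x,y)}
\end{equation}
uniformly in $x,y\in X$; see \cite{Zel} and \cite{MM}, respectively. We multiply $\bs$ by a constant so that each $s_i$ has covariance $\pi^k\Pi$. This does not change $Z$.

At each $x\in M$ choose K\"ahler normal coordinates $z$ for the rescaled metric, and a holomorphic frame $e$ of $L^d|_M$ with $|e|^2=e^{-\varphi}$, such that
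\begin{equation}\label{CHART}
\varphi(z)=|z|^2+O(|z|^4/d)\qquad\mbox{for }|z|\leq c\sqrt d .
\end{equation}
This expansion can be differentiated, and it is uniform in $x$. In particular the metric is $1+O(|z|^2/d)$ times the Euclidean one. We call this {\em the chart at $x$}, and write $\bs=F_x\,e$ in it. For the Chern connection we have $\nabla\bs=(DF_x-F_x\,\partial\varphi)\,e$.

The symbol $d=\infty$ will refer to the system (\ref{GAF}), with $M=\C^n$ and $|\bs|=|\ff|e^{-|z|^2/2}$. For $U$ unitary and $a\in\C^n$, the map
\begin{equation}\label{WEYL}
\ff(z)\mapsto\ff(Uz+a)\,e^{-\langle Uz,a\rangle-|a|^2/2}
\end{equation}
preserves the covariance $e^{\langle z,z'\rangle}$ of each component, and hence the law of $\ff$. It provides the chart at $a$.

\begin{lemma}\label{LEM:UNIV}
Let $d\to\infty$, and let $x_1,\dots,x_l\in M$ be points, depending on $d$, whose mutual distances tend to infinity. Then $(F_{x_1},\dots,F_{x_l})$ converges in law, for uniform convergence on compact sets, to $l$ independent copies of $\ff$. The covariances converge as well.
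\end{lemma}

\begin{proof}
This is the scaling limit of \cite{BSZ,BHR}. The covariance of a component of $F_x$ is holomorphic in $z$ and antiholomorphic in $z'$. On the diagonal it tends to $e^{|z|^2}$, by (\ref{BERGMAN}) and (\ref{CHART}). Such a kernel is determined by its values on the diagonal, so the Cauchy--Schwarz inequality and Montel's theorem show that it tends to $e^{\langle z,z'\rangle}$. Covariances between different charts tend to zero by (\ref{BERGMAN}). Tightness follows from the bounded variances and the sub-mean value inequality.
\end{proof}

The points in Lemma \ref{LEM:UNIV} are arbitrary, so its consequences hold uniformly on $M$. Define
\begin{equation*}
A_\rho(x):=1+\sup_{B(x,\rho)}|\bs|\qquad\mbox{and}\qquad\tau(x):=|\bs(x)|+\sigma(\nabla\bs(x)).
\end{equation*}
For fixed $\rho$, the sub-mean value inequality gives $\|A_\rho(x)\|_\nu\leq C_\nu$ for all $\nu$. By the Cauchy estimates, the covariant derivatives of $\bs$ of order at most three are bounded by $CA_\rho(x)$ on $B(x,\rho-1)$.

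\begin{lemma}\label{LEM:TRANS}
Let $d\leq\infty$, $x\in M$, $\rho\geq1$ and $0<\theta<1$. With probability at least $1-C\rho^{2n}\theta$,
\begin{equation}\label{TRANS}
|\bs|\leq1/\theta\qquad\mbox{and}\qquad\tau\geq\theta\qquad\mbox{on }B(x,\rho).
\end{equation}
In particular, $\bs$ almost surely vanishes transversally.
\end{lemma}

\begin{proof}
By a covering argument we may take $\rho=1$. The covariance matrix of $(\bs(y),\nabla\bs(y))$ tends to the identity. Its density is therefore at most $C$ times that of a Gaussian vector with independent entries of variance $2$. If $\tau(y)\leq2\theta$, then $|\bs(y)|\leq2\theta$, and some row of $\nabla\bs(y)$ is within $2\sqrt r\,\theta$ of the span of the others. Hence
\begin{equation*}
\Pr(\tau(y)\leq2\theta)\leq C\theta^{2r}\theta^{2(n-r+1)}=C\theta^{2n+2}.
\end{equation*}
Put $a:=\theta^{-1/2n}$, so that $\Pr(A_3(x)>a)\leq C\theta$. If $A_3(x)\leq a$ and $\tau<\theta$ somewhere in $B(x,1)$, then $\tau\leq2\theta$ on a ball of radius $c\theta/a$ inside $B(x,2)$. By Markov's inequality this has probability at most $C(a/\theta)^{2n}\theta^{2n+2}=C\theta$.
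\end{proof}

\section{Moments of the Intrinsic Distance}\label{SEC:MOMENTS}

In this section $d\leq\infty$. The following deterministic lemma is proved in Appendix \ref{APP:CONN}. We write $B_\rho:=\{z\in\C^n:|z|<\rho\}$.

\begin{lemma}\label{LEM:CONN}
Let $r<n$ and let $t$ be larger than an absolute constant. Suppose that $F:B_{4t}\to\C^r$ is holomorphic and satisfies
\begin{equation}\label{CONN_HYP}
|F(z)|\leq e^{t+|z|^2/2}\qquad\mbox{and}\qquad|F(z)|+\sigma(DF(z))\geq e^{-t+|z|^2/2}.
\end{equation}
Then $F$ has a zero in $B_{3t}$, and all of its zeros in $B_t$ lie in one connected component of $F^{-1}(0)\cap B_{3t}$.
\end{lemma}

Volume estimates will turn connectedness into a bound on lengths.

\begin{lemma}\label{LEM:VOL}
{\rm(1)} Every intrinsic ball of radius $1/2$ in $Z$ has volume at least $c$.

{\rm(2)} For $x\in M$ and $\rho,\nu\geq1$ we have $\|\Vol(Z\cap B(x,\rho))\|_\nu\leq C_\nu\rho^{2n}$.
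\end{lemma}

\begin{proof}
(1) Work in the chart at the center of the ball. We may use the Euclidean metric, for which the complex submanifold $Z$ is minimal. Let $V(\rho)$ be the volume of the intrinsic ball of radius $\rho\leq1/4$. The divergence theorem for the position vector field gives $2(n-r)V(\rho)\leq\rho V'(\rho)$ for almost all $\rho$. Thus $V(\rho)/\rho^{2(n-r)}$ is non-decreasing, and at $\rho=0$ it tends to the volume of the Euclidean unit ball.

(2) We may take $\rho=1$. Let $Z^j:=\{s_1=\dots=s_j=0\}\cap M$, which is almost surely smooth, and let $V_j$ be the volume of $Z^j\cap B(x,1+r-j)$. Take a cutoff $\chi$ with bounded $C^2$ norm that equals $1$ on $B(x,1+r-j)$ and is supported in $B(x,2+r-j)$. With $\omega$ the rescaled form, the Poincar\'e--Lelong formula on $Z^{j-1}$ reads
\begin{equation*}
\pi\int_{Z^j}\chi\,\omega^{n-j}=\int_{Z^{j-1}}\chi\,\omega^{n-j+1}+\int_{Z^{j-1}}\log|s_j|\;i\partial\bar\partial\chi\wedge\omega^{n-j}.
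\end{equation*}
The section $s_j$ is independent of $Z^{j-1}$, and $\|\log|s_j(y)|\|_\nu\leq C_\nu$ for all $y$. Minkowski's inequality, applied conditionally on $Z^{j-1}$, gives $\|V_j\|_\nu\leq C_\nu\|V_{j-1}\|_\nu$. Finally $V_0\leq C$.
\end{proof}

For $x\in M$ let $\cP(x)$ be the set of points of $Z$ nearest to $x$. Define
\begin{equation*}
T(x,y):=\sup_{p\in\cP(x),\ q\in\cP(y)}\min\{\dist_Z(p,q),d\}\qquad\mbox{and}\qquad D(x):=\sup_{y,y'\in B(x,2)}T(y,y').
\end{equation*}
The function $T$ is symmetric and satisfies the triangle inequality. The truncation at $d$ will be harmless, because the distances of interest have order $\sqrt d$.

\begin{proposition}\label{PROP:MOMENTS}
For all $x,y\in M$ and $\nu\geq1$,
\begin{equation}\label{MOMENTS}
\|D(x)\|_\nu\leq C_\nu\qquad\mbox{and}\qquad\|T(x,y)\|_\nu\leq C_\nu\big(1+\dist(x,y)\big).
\end{equation}
Moreover, $\sup_{x\in M}\dist(x,Z)\leq5d^{1/5}$ with probability tending to one as $d\to\infty$.
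\end{proposition}

\begin{proof}
Let $t_0\leq t\leq d^{1/5}$, where $t_0$ is a large constant. Let $\mathcal G_t$ be the event (\ref{TRANS}) with $\rho=20t$ and $\theta=e^{-t/2}$. It fails with probability at most $Ce^{-t/4}$. On $B_{16t}$ we have $\varphi=|z|^2+o(1)$ and $|\partial\varphi|\leq Ct$. Hence on $\mathcal G_t$ Lemma \ref{LEM:CONN} applies to $F_x$, both with the parameter $t$ and with the parameter $4t$.

The first application gives a zero in $B_{3t}$. Taking $t=d^{1/5}$ and a union bound over a $1$-net of $M$ proves the last assertion. It also shows that $\cP(y)\subset B_{4t}$ for $y\in B(x,2)$. By the second application, all of these sets lie in one connected set $\Sigma\subset Z\cap B(x,13t)$.

Choose a maximal subset of $\Sigma$ whose points are at intrinsic distance at least $1$ from one another. By Lemma \ref{LEM:VOL}(1) it has at most $C\,\Vol(Z\cap B(x,14t))$ elements. The intrinsic unit balls about these points cover the connected set $\Sigma$, so
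\begin{equation*}
D(x)\leq C\,\Vol(Z\cap B(x,14t))\qquad\mbox{on }\mathcal G_t .
\end{equation*}
Decompose according to the least integer $t$ for which $\mathcal G_t$ holds, and use $D(x)\leq d$ if there is none. The Cauchy--Schwarz inequality and Lemma \ref{LEM:VOL}(2) give
\begin{equation*}
E\,D(x)^\nu\leq C_\nu\sum_{t\geq t_0}t^{2n\nu}e^{-t/8}+Cd^\nu e^{-d^{1/5}/4},
\end{equation*}
where the last term is absent for $d=\infty$. This is the first bound in (\ref{MOMENTS}). The second follows by cutting a geodesic from $x$ to $y$ into pieces of length at most $1$.
\end{proof}

\begin{lemma}\label{LEM:CHAIN}
Let $1\leq\rho\leq R\leq2\,\diam(M)$, and let $B\subset M$ be a ball of radius $R<\infty$. Then
\begin{equation*}
E\,\sup\{T(x,y)\,:\,x,y\in B,\ \dist(x,y)\leq\rho\}\leq C\sqrt{\rho R}.
\end{equation*}
\end{lemma}

\begin{proof}
We use Kolmogorov's chaining. Choose $J$ with $2^{J-1}<\rho\leq2^J$, and let $\Gamma_j$ be a maximal $2^j$-separated subset of $B$. For $j\leq J$, let $W_j$ be the maximum of $T$ over pairs of points of $\Gamma_j\cup\Gamma_{j+1}$ at distance at most $3\cdot2^j$. There are at most $C(R/2^j)^{2n}$ such pairs. Thus (\ref{MOMENTS}) with $\nu=4n$ gives $EW_j\leq C2^j(R/2^j)^{1/2}$, and likewise $E\max_{\Gamma_0}D\leq CR^{1/2}$. The supremum in the statement is at most $2\max_{\Gamma_0}D+2\sum_{j=0}^JW_j$.
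\end{proof}

\section{Proof of Theorem \ref{THM:METRIC}: the constant $\kappa_{n,r}$ and the upper bound}\label{SEC:UPPER}

Write $T_\infty$ for the function $T$ of the system (\ref{GAF}), and $e_1:=(1,0,\dots,0)$. The map (\ref{WEYL}) with $U=I$ and $a=e_1$ is mixing, because $\ff$ is Gaussian and its normalized covariance has modulus $e^{-|z-z'|^2/2}$. The array $T_\infty(je_1,j'e_1)$ is therefore stationary and ergodic. It is also non-negative, subadditive and integrable. By Kingman's theorem \cite{King}, $T_\infty(0,je_1)/j$ converges in $L^1$ to a constant. We define
\begin{equation}\label{KAPPA}
\kappa_{n,r}:=\lim_{j\to\infty}\frac{E\,T_\infty(0,je_1)}j<\infty .
\end{equation}
By invariance and (\ref{MOMENTS}), $T_\infty(Rx,Ry)/R\to\kappa|x-y|$ in $L^1$ for all $x,y\in\C^n$. Apply this to the points of a fine finite net of $B_1$, and use Lemma \ref{LEM:CHAIN} for the other points. This gives
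\begin{equation}\label{SHAPE}
\frac1R\sup_{x,y\in B_R}\big|T_\infty(x,y)-\kappa|x-y|\big|\longrightarrow0\qquad\mbox{in probability as }R\to\infty .
\end{equation}

\begin{proposition}\label{PROP:UPPER}
For fixed $x,y\in M$ we have $\limsup_{d\to\infty}E\,T(x,y)/\sqrt d\leq\kappa\,\dist_0(x,y)$.
\end{proposition}

\begin{proof}
Fix an integer $R\geq1$. We claim that
\begin{equation}\label{USC}
\limsup_{d\to\infty}\ \sup_{\dist(x',y')=R}E\,T(x',y')\leq E\,T_\infty(0,Re_1).
\end{equation}
Take any sequence of pairs $(x'_d,y'_d)$ at distance $R$. After rotating the chart at $x'_d$, the point $y'_d$ tends to $Re_1$. By Lemma \ref{LEM:UNIV} and Skorokhod's representation theorem, we may assume that $F_{x'_d}\to\ff$ almost surely.

Since $\ff$ vanishes transversally, the zero sets converge smoothly on compact sets. Hence any sequences $p_d\in\cP(x'_d)$ and $q_d\in\cP(y'_d)$ are bounded, and their limit points $p$ and $q$ are zeros of $\ff$ nearest to $0$ and $Re_1$. A smooth path from $p$ to $q$ in $\ff^{-1}(0)$ is a limit of paths from $p_d$ to $q_d$ in $Z$, with convergence of lengths. It follows that $\limsup T(x'_d,y'_d)\leq T_\infty(0,Re_1)$ almost surely. The variables $T(x'_d,y'_d)$ are uniformly integrable by (\ref{MOMENTS}), and (\ref{USC}) follows.

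Now cut a shortest geodesic from $x$ to $y$ into pieces of length $R$ and one shorter piece. The upper limit in the statement is then at most $\dist_0(x,y)\,E\,T_\infty(0,Re_1)/R$. Let $R\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{THM:METRIC}: the lower bound}\label{SEC:LOWER}

A path could try to save length by visiting atypical regions. We first show that such regions are rare in the scaling limit, and then that no long path can spend much of its time in them.

Let $R$ be large and put $\eta:=e^{-\sqrt R}$. For $a\geq0$, let $\Lambda_x(\bs,a)\in[R,\infty]$ be the infimum of the lengths of the paths in the compact set
\begin{equation*}
\{y\in\overline{B(x,2R)}\,:\,|\bs(y)|\leq a\}
\end{equation*}
whose endpoints are at distance at least $R$. When finite, the infimum is attained. Let $\Lambda^\infty_R$ denote $\Lambda_0(\bs,2\eta)$ for $d=\infty$.

\subsection{Short crossings are rare}

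\begin{lemma}\label{LEM:CROSS}
If $\lambda<\kappa$, or if $\lambda=1$, then $\Pr(\Lambda^\infty_R\leq\lambda R)\to0$ as $R\to\infty$.
\end{lemma}

\begin{proof}
By Lemma \ref{LEM:TRANS} we may assume that (\ref{TRANS}) holds on $B_{3R}$ with $\theta=R^{-3n}$. The Cauchy estimates then bound $|D\ff|$ and $|D^2\ff|$ by $R^Ce^{|z|^2/2}$ on $B_{2R+1}$.

Let $\lambda<\kappa$. On the set $\{|z|<2R+1,\ |\bs|<4\eta\}$ we have $\sigma(D\ff)\geq\frac\theta2e^{|z|^2/2}$. There the Newton vector field $V:=-D\ff^*(D\ff\,D\ff^*)^{-1}\ff$ satisfies
\begin{equation*}
|V|\leq R^C|\bs|\qquad\mbox{and}\qquad DV=-P+O(R^C|\bs|),
\end{equation*}
where $P$ is the orthogonal projection onto $(\ker D\ff)^\perp$. Along its flow, $\ff(z(t))=e^{-t}\ff(z(0))$. Start at a point with $|z|\leq2R$ and $|\bs|\leq2\eta$. As long as the trajectory has moved by less than $1/(10R)$, we have $|\bs|\leq3\eta e^{-t}$, and so it has in fact moved by at most $3R^C\eta$. The flow therefore exists for all time and converges uniformly to a map into $\ff^{-1}(0)$. Since $P\geq0$, it stretches lengths by at most $\exp(O(R^C\eta))=1+o(1)$. A path realizing $\Lambda^\infty_R$ is thus carried to a path in $\ff^{-1}(0)\cap B_{3R}$ of length at most $(1+o(1))\Lambda^\infty_R$, with endpoints at distance at least $R-1$. Now apply (\ref{SHAPE}).

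Let $\lambda=1$. If $\Lambda^\infty_R=R$, then $|\bs|\leq2\eta$ on a straight segment of length $R$. The function $|\bs|$ is $C/\theta$-Lipschitz on $B_{2R+1}$. Hence the set of pairs $(z,v)\in B_{3R}\times\mathbb S^{2n-1}$ such that
\begin{equation*}
|\bs(z+jv)|\leq3\eta\qquad\mbox{for }j=0,\dots,2n
\end{equation*}
has measure at least $c(\eta\theta)^{4n-1}$. By (\ref{WEYL}), the values of $s_1$ at these $2n+1$ points have, up to phases, the positive definite covariance matrix $(e^{-(j-j')^2/2})$. The expected measure of the set is therefore at most $CR^{2n}\eta^{4n+2}$. Markov's inequality finishes the proof.
\end{proof}

\subsection{Counting paths}

\begin{proposition}\label{PROP:LOWER}
For every $\delta\in(0,1)$ there are $\gamma>0$ and $R_0$ with the following property. Suppose that $R\geq R_0$, $\lambda\geq1$ and $\Pr(\Lambda^\infty_R\leq\lambda R)<\gamma$. Then, with probability tending to one as $d\to\infty$,
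\begin{equation}\label{LOWER}
\dist_Z(p,q)\geq\big((1-\delta)\lambda+\delta\big)\,\dist(p,q)-d^{1/4}\qquad\mbox{for all }p,q\in Z .
\end{equation}
\end{proposition}

\begin{proof}
Call $x\in M$ {\em bad} if $\Lambda_x(\bs,0)\leq\lambda R$. If $F_x\to\ff$ on compact sets, then $\liminf\Lambda_x(\bs,2\eta)\geq\Lambda^\infty_R$ by the Arzel\`a--Ascoli theorem. So Lemma \ref{LEM:UNIV} gives, for large $d$ and all $x$,
\begin{equation}\label{ONE_BOX}
\Pr\big(\Lambda_x(\bs,2\eta)\leq\lambda R\big)\leq\gamma .
\end{equation}

{\em Step 1: Decoupling.} Let $x_1,\dots,x_j\in M$ have mutual distances at least $20R$. We show that
\begin{equation}\label{PEIERLS}
\Pr(x_1,\dots,x_j\mbox{ are all bad})\leq(8\gamma)^{j/2}.
\end{equation}
For large $d$, the balls $U_i\subset X$ of radius $6R$ about the $x_i$ are disjoint. Realize $\bs$ as $\pi^{k/2}\Pi W$, where $W$ is an $r$-tuple of independent complex white noises on $X$ with values in $L^d$. Put
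\begin{equation*}
\bs'_i:=\pi^{k/2}\Pi(1_{U_i}W)\qquad\mbox{and}\qquad\bs''_i:=\bs-\bs'_i .
\end{equation*}
These sections are holomorphic, and the $\bs'_i$ are independent. Let $\mathcal E'_i$ be the event $\Lambda_{x_i}(\bs'_i,\eta)\leq\lambda R$, and let $\mathcal E''_i$ be the event $\sup_{B(x_i,2R)}|\bs''_i|>\eta$.

The sum $\Xi:=\sum_i\int_{B(x_i,3R)}|\bs''_i|^2$ equals $\|\Psi W\|^2$ for an integral operator $\Psi$. Its kernel is bounded by $\pi^{k/2}|\Pi(y,y')|$ and vanishes unless $\dist_X(y,y')\geq3R$. For large $R$, (\ref{BERGMAN}) and Schur's test give $\|\Psi\|^2\leq e^{-cR}$, and the square of the Hilbert--Schmidt norm is at most $je^{-cR}$. If $\psi_\alpha$ are the eigenvalues of $\Psi^*\Psi$, then
\begin{equation*}
E\exp\big(\tfrac12e^{cR}\,\Xi\big)=\prod_\alpha\big(1-\tfrac12e^{cR}\psi_\alpha\big)^{-1}\leq\exp\Big(e^{cR}\sum_\alpha\psi_\alpha\Big)\leq e^j .
\end{equation*}
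If all of the $\mathcal E''_i$ hold, then $\Xi\geq j\eta^2/C$ by the sub-mean value inequality. Since $\eta^2e^{cR}\to\infty$, this has probability at most $\gamma^j$ once $R_0$ is large in terms of $\gamma$. The same bound applies to every subfamily of the points.

Outside $\mathcal E''_i$ we have $\Lambda_{x_i}(\bs,0)\geq\Lambda_{x_i}(\bs'_i,\eta)\geq\Lambda_{x_i}(\bs,2\eta)$. Thus the independent events $\mathcal E'_i$ have probability at most $2\gamma$, by (\ref{ONE_BOX}), and one of $\mathcal E'_i,\mathcal E''_i$ holds whenever $x_i$ is bad. In each of the $2^j$ ways of choosing between them, at least half of the events are of the same kind. This proves (\ref{PEIERLS}).

{\em Step 2: Chains.} Let $\Gamma$ be a maximal $R/3$-separated subset of $M$. It has at most $Cd^n$ points, and each ball of radius $20R$ contains at most $C_0$ of them, where $C_0$ does not depend on $R$. A {\em chain} is a sequence of distinct points of $\Gamma$ with consecutive distances at most $2R$. Any $j$ points of $\Gamma$ contain a $20R$-separated subset with at least $j/C_0$ elements. The probability that some chain of $l$ points has at least $\delta l$ bad points is therefore at most
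\begin{equation*}
Cd^n(2C_0)^l(8\gamma)^{\delta l/(2C_0)}\leq Cd^n2^{-l},
\end{equation*}
provided $\gamma$ is small in terms of $\delta$. So, with probability tending to one, this happens for no $l\geq\log^2d$.

{\em Step 3: Paths.} Take a path in $Z$ from $p$ to $q$. Let $p_0:=p$. As long as $\dist(p_i,q)>R$, let $p_{i+1}$ be the last point of the path in $\overline{B(p_i,R)}$. This produces points $p_0,\dots,p_l$ with mutual distances at least $R$, with consecutive distances equal to $R$, and with $l\geq\dist(p,q)/R-1$. Choose $x_i\in\Gamma$ within $R/3$ of $p_i$. Then $x_0,\dots,x_{l-1}$ is a chain.

Between $p_i$ and $p_{i+1}$ the path runs from the center of $B(p_i,R)\subset B(x_i,2R)$ to its boundary. This part has length at least $R$, and at least $\lambda R$ unless $x_i$ is bad. Step 2 now gives (\ref{LOWER}) when $l\geq\log^2d$. For smaller $l$, the right side of (\ref{LOWER}) is negative.
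\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{THM:METRIC}]
Fix distinct $x,y\in M$. By the last assertion of Proposition \ref{PROP:MOMENTS}, the inequality (\ref{LOWER}) implies that
\begin{equation}\label{LOWER_T}
T(x,y)/\sqrt d\geq\big((1-\delta)\lambda+\delta\big)\,\dist_0(x,y)-o(1)
\end{equation}
with probability tending to one.

First take $\delta=1/2$. By Lemma \ref{LEM:CROSS} there is $R\geq R_0$ with $\Pr(\Lambda^\infty_R\leq R)<\gamma$. Then $\Pr(\Lambda^\infty_R\leq\lambda R)<\gamma$ for some $\lambda>1$. Comparing (\ref{LOWER_T}) with Proposition \ref{PROP:UPPER} gives $\kappa\geq(1+\lambda)/2>1$.

Next take any $\delta\in(0,1)$ and any $\lambda\in[1,\kappa)$. Lemma \ref{LEM:CROSS} shows that (\ref{LOWER_T}) holds again. Hence the negative part of $T(x,y)/\sqrt d-\kappa\,\dist_0(x,y)$, which is bounded, tends to zero in $L^1$. By Proposition \ref{PROP:UPPER}, so does the positive part. Using a finite net and Lemma \ref{LEM:CHAIN} with $B=M$, we obtain
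\begin{equation*}
\sup_{x,y\in M}\big|T(x,y)/\sqrt d-\kappa\,\dist_0(x,y)\big|\longrightarrow0\qquad\mbox{in probability.}
\end{equation*}
In particular, with probability tending to one we have $T<d$ everywhere, and then $T=\dist_Z$ on $Z\times Z$. Together with Proposition \ref{PROP:MOMENTS}, this is (\ref{EQN:METRIC}) in the original metric.
\end{proof}

\begin{proof}[Proof of Corollary \ref{COR:DIAM}]
We use the original metric. The statement about diameters is immediate. Let $\delta_d$ be the left side of (\ref{EQN:METRIC}) and suppose that $n-r\geq2$. By the Lefschetz hyperplane theorem, $\pi_1(Z_d)\to\pi_1(M)$ is an isomorphism.

Cut a shortest non-contractible loop of $M$ into a fixed number of arcs, each much shorter than $1/\kappa$ times the injectivity radius. Replace the vertices by nearest points of $Z_d$ and join these by shortest paths in $Z_d$. For small $\delta_d$ the new loop is homotopic to the old one in $M$, so $\syst(Z_d)\leq\kappa\,\syst(M)+C\delta_d$.

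Conversely, a shortest non-contractible loop of $Z_d$ can now be cut into a bounded number of arcs shorter than the injectivity radius of $M$. The geodesic polygon with the same vertices is non-contractible in $M$. Hence $\syst(Z_d)\geq\kappa\,\syst(M)-C\delta_d$.
\end{proof}

\section{Reduction of Theorem \ref{THM:SYSTOLE} to a Count of Critical Points}\label{SEC:NECKS}

Let $r=n-1$ and $\eps:=d^{-n/4}$. In the rescaled metric we must prove that $\Pr(\syst(Z)>t\eps)\to e^{-\mu t^4}$.

\subsection{Almost singular points}

We use the classical Cayley trick to replace the system by one section. Let $Y:=M\times\CP^{r-1}$, which has dimension $N:=2n-2$. The second factor carries the Fubini--Study metric of the Introduction and is not rescaled. Define a holomorphic section of $L^d\boxtimes\mathcal O(1)$ by
\begin{equation*}
\cS(x,[\xi]):=\xi_1s_1(x)+\dots+\xi_rs_r(x),
\end{equation*}
and let $\cH$ be the $(2,0)$ part of its covariant Hessian. To study a point $y=(x,[\xi])$, we make a unitary change of basis in $\C^r$ so that $\xi=(1,0,\dots,0)$. This preserves $Z$ and the law of $\bs$. Write $F_x=(F_1,F')$ with $F'=(F_2,\dots,F_r)$. Near $y$, the section $\cS$ is represented by
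\begin{equation*}
S(z,\zeta)=F_1(z)+\zeta\cdot F'(z),\qquad\mbox{with the weight}\qquad\Phi=\varphi(z)+\log(1+|\zeta|^2).
\end{equation*}
With $H:=D^2F_1(0)$ and $G:=DF'(0)$, we have
\begin{equation}\label{JETS}
\cS(y)=F_1(0),\qquad\nabla\cS(y)=\big(DF_1(0),F'(0)\big),\qquad\cH(y)=\begin{bmatrix}H&G^\intercal\\G&0\end{bmatrix}.
\end{equation}
If $\det\cH(y)\neq0$, then $\ker G$ has dimension two. Let $Q$ be the restriction of the form $H$ to $\ker G$, and let $\sigma_1,\sigma_2$ be its singular values. A unitary basis adapted to $\ker G$ shows that
\begin{equation}\label{DET}
|\det\cH|=\det(GG^*)\,\sigma_1\sigma_2 .
\end{equation}
(For $n=2$, the matrix $G$ is empty and $Q=H$.) Put $\cL_Q:=\cL\big(\sqrt{2/\sigma_1},\sqrt{2/\sigma_2}\big)$.

\begin{definition}
A {\em neck} is a point $y\in Y$ with $\nabla\cS(y)=0$ and $\det\cH(y)\neq0$. Its {\em waist} is $\ell(y):=|\cS(y)|^{1/2}\cL_Q$. We let $\cN(t)$ be the number of necks with $\ell(y)\leq t\eps$. A point $y=(x,[\xi])$ is called
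\begin{enumerate}
\item {\em $b$-thin} if $|\cS(y)|\leq bA_2(x)\eps^2$ and $|\nabla\cS(y)|\leq bA_2(x)\eps$;
\item {\em $K$-regular} if $A_2(x)\leq K$ and $|\det\cH(y)|\geq1/K$.
\end{enumerate}
\end{definition}

Since $\sigma_1,\sigma_2\leq CA_2(x)$, every neck counted by $\cN(t)$ is $Ct^2$-thin.

\begin{lemma}\label{LEM:THIN}
For fixed $b$,
\begin{equation*}
\lim_{K\to\infty}\ \limsup_{d\to\infty}\ \Pr\big(\mbox{some $b$-thin point is not $K$-regular}\big)=0 .
\end{equation*}
\end{lemma}

\begin{proof}
Fix $K$ and take $d$ large in terms of $K$. For $y=(x,[\xi])$, let $\mathcal E_y$ be the event that
\begin{equation*}
|\cS(y)|\leq CA_3(x)\eps^2,\qquad|\nabla\cS(y)|\leq CA_3(x)\eps,\qquad\mbox{and either }A_3(x)>K\mbox{ or }|\det\cH(y)|\leq2/K .
\end{equation*}
Here $C$ depends on $b$ but not on $K$. If $y_0$ is $b$-thin and not $K$-regular, Taylor's formula shows that $\mathcal E_y$ holds for all $y$ within $\eps$ of $y_0$. Since $\Vol(Y)=C\eps^{-4}$, the probability in the statement is at most $C\eps^{-2N-4}\sup_y\Pr(\mathcal E_y)$.

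The vector $\bm v:=(\cS(y),\nabla\cS(y))\in\C^{N+1}$ has covariance matrix close to the identity. The section $\tilde\bs:=\bs-E(\bs\mid\bm v)$ is independent of $\bm v$, and $|\bs-\tilde\bs|\leq C|\bm v|$ on $M$. Let $\tilde A$ and $\tilde\cH$ be the values of $A_3(x)$ and $\cH(y)$ for $\tilde\bs$. On $\mathcal E_y$ we have $|\bm v|\leq CA_3(x)\eps$. It follows that $A_3(x)\leq2\tilde A$, and that either $\tilde A>K/2$ or $|\det\tilde\cH|\leq3/K$. Integrating first over $\bm v$, we get
\begin{equation*}
\Pr(\mathcal E_y)\leq C\eps^{2N+4}\,E\Big[\tilde A^{2N+2}\,;\ \tilde A>K/2\mbox{ or }|\det\tilde\cH|\leq3/K\Big].
\end{equation*}
All moments of $\tilde A$ are bounded. By Lemma \ref{LEM:UNIV}, $\tilde\cH$ converges in law to the matrix (\ref{JETS}) of $\ff$, which is almost surely invertible by (\ref{DET}). The last expectation therefore tends to zero when $d\to\infty$ and then $K\to\infty$.
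\end{proof}

\subsection{The shape of a neck}\label{SUBSEC:SHAPE}

Consider any sequence of systems with $d\to\infty$, together with necks $y_d=(x_d,[\xi_d])$ such that
\begin{equation}\label{COMPACT}
\sup_{B(x_d,1)}|\bs|\leq C,\qquad|\det\cH(y_d)|\geq c,\qquad|\cS(y_d)|\leq C\eps^2 .
\end{equation}
By (\ref{JETS}) we have $DF_1(0)=0$ and $F'(0)=0$. Along a subsequence,
\begin{equation*}
\big(\eps^{-2}F_1(\eps w),\ \eps^{-1}F'(\eps w)\big)\longrightarrow\big(a+\tfrac12H(w,w),\ Gw\big)
\end{equation*}
on compact subsets of $\C^n$. Here $a,H,G,Q$ now denote limits, $G$ is onto, $Q$ is non-degenerate, and $\ell(y_d)/\eps\to\ell_\infty:=|a|^{1/2}\cL_Q$.

Suppose that $a\neq0$. Then the limiting map vanishes transversally, so $\eps^{-1}Z$ converges smoothly on compact sets to a conic $\cC\subset\ker G$. By the Takagi factorization of $Q$, there are unitary coordinates on $\ker G$ in which
\begin{equation*}
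\cC=\{\sigma_1w_1^2+\sigma_2w_2^2=2|a|\}=\big\{\big(a_1\cos(u+iv),\,a_2\sin(u+iv)\big)\big\},\qquad a_j:=\sqrt{2|a|/\sigma_j}.
\end{equation*}
This is a cylinder with the metric
\begin{equation}\label{CYLINDER}
\big(a_1^2\sin^2u+a_2^2\cos^2u+(a_1^2+a_2^2)\sinh^2v\big)(du^2+dv^2).
\end{equation}
The projection onto $\{v=0\}$ does not increase lengths. Hence the real ellipse $\{v=0\}$, which has length $\ell_\infty$, is a shortest non-contractible loop of $\cC$.

\begin{lemma}\label{LEM:ESSENTIAL}
Suppose that $a\neq0$ and that the systems vanish transversally. Let $\gamma_d\subset Z$ be simple closed curves such that $\eps^{-1}\gamma_d$ converges smoothly to the real ellipse. Then $\gamma_d$ is not contractible in $Z$ for large $d$.
\end{lemma}

\begin{proof}
Otherwise $\gamma_d$ bounds a disc $\Omega\subset Z$. Along $Z$, the product $J:=\nabla s_1\wedge\dots\wedge\nabla s_r$ is a nowhere vanishing holomorphic section of $\det T^*M\otimes TZ\otimes L^{rd}$. Computing the curvature of this bundle with the frame $J$ gives
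\begin{equation*}
-\Delta_Z\log|J|=\mathcal K+2r+O(1/d).
\end{equation*}
Here $\mathcal K$ is the Gauss curvature of $Z$, and the error term is a Ricci curvature of the rescaled metric of $M$. Integrate over $\Omega$ and apply the Gauss--Bonnet formula:
\begin{equation}\label{GB}
\big(2r+O(1/d)\big)\,{\rm Area}(\Omega)=-2\pi+\int_{\gamma_d}k_g-\int_{\gamma_d}\partial_{\bf n}\log|J| ,
\end{equation}
where $k_g$ is the geodesic curvature and ${\bf n}$ is the outer normal. Both integrals are invariant under dilation of the metric. Also, $\eps^{-1}|J|(\eps w)$ converges smoothly to a positive multiple of $(\sigma_1^2|w_1|^2+\sigma_2^2|w_2|^2)^{1/2}$. This function and the metric (\ref{CYLINDER}) are even in $v$, so both integrals tend to zero. The right side of (\ref{GB}) is then negative, which is impossible.
\end{proof}

\begin{proposition}\label{PROP:REDUCTION}
Let $t>\delta>0$. There is $b$ such that the following holds for every $K$ and all $d\geq d_0(t,\delta,K)$. Suppose that $\bs$ vanishes transversally and that every $b$-thin point is $K$-regular.
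\begin{enumerate}
\item If $\syst(Z)\leq t\eps$, then $\cN(t+\delta)\geq1$.
\item If $\cN(t-\delta)\geq1$ and $\cN(\delta)=0$, then $\syst(Z)\leq t\eps$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $b=C_1(t+t^2)$ with $C_1$ large. For each part we suppose that there is a sequence of counterexamples with $d\to\infty$, and we pass to subsequences freely.

(1) Let $p$ be a point on a non-contractible loop of length at most $t\eps$. We claim that $\sigma(\nabla\bs(p))\leq bA_2(p)\eps$. In the chart at $p$, the loop lies in the product of the balls of radius $2t\eps$ in $\ker DF_p(0)$ and in its orthogonal complement. There $|D^2F_p|\leq CA_2(p)$. If the claim failed, the contraction mapping proof of the implicit function theorem would show that the part of $Z$ in this product is a graph over the first factor. The loop would then be contractible.

It follows that $y=(p,[\xi])$ is $b$-thin for some $\xi$, and hence $K$-regular. In the coordinates at $y$, the functions $\eps^{-2}S(\eps z,\eps\zeta)$ converge to a polynomial of degree two with invertible Hessian. This polynomial has a non-degenerate critical point. The equation $\nabla\cS=0$ reads $\partial S=S\,\partial\Phi$, and after the same rescaling its right side is $O(\eps^2)$ in $C^1$ on compact sets. So there are necks $y_d$ within $O(\eps)$ of $y$ that satisfy (\ref{COMPACT}).

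Since $\cN(t+\delta)=0$, their limit has $\ell_\infty\geq t+\delta$, and in particular $a\neq0$. After dilation by $\eps^{-1}$, our loop lies in an annulus of $\eps^{-1}Z$ that converges smoothly to a fixed annulus $\{|v|\leq v_0\}\subset\cC$. Its length is at most $t<\ell_\infty$, so for large $d$ it is contractible in that annulus. This is a contradiction.

(2) There are necks with $\delta\eps<\ell(y_d)\leq(t-\delta)\eps$. They are $b$-thin and $K$-regular, so they satisfy (\ref{COMPACT}), and $\delta\leq\ell_\infty\leq t-\delta$. Lemma \ref{LEM:ESSENTIAL} provides non-contractible loops of length $(\ell_\infty+o(1))\eps<t\eps$.
\end{proof}

\section{Proof of Theorem \ref{THM:SYSTOLE}: the Kac--Rice Formula for Necks}\label{SEC:KR}

We use the Kac--Rice formula in the following form. Let $V$ be a Gaussian random element of a finite-dimensional space of smooth sections of a Euclidean vector bundle over a Riemannian manifold $U$. Suppose that the rank equals $\dim U$ and that each $V(u)$ has a non-degenerate density $p_u$. Then, for every Borel weight $w\geq0$,
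\begin{equation}\label{KR}
E\sum_{\substack{V(u)=0\\ \det\nabla V(u)\neq0}}w(u,V)=\int_Up_u(0)\,E\Big[w(u,V)\,|\det\nabla V(u)|\ \Big|\ V(u)=0\Big]\,du .
\end{equation}
This is the coarea formula for the two projections of the manifold $\{(u,V):V(u)=0\}$; compare \cite[Section 3]{BHR}, \cite[Section 2]{BSZ} and \cite[Chapter 6]{AW}.

Fix $t$ and $K$, and let $\cN_K(t)$ be the number of $K$-regular necks with $\ell(y)\leq t\eps$. Covariance matrices degenerate along the diagonal, and correlation functions can blow up there \cite{BHR}. The next lemma shows that we never need to approach it.

\begin{lemma}\label{LEM:SEPARATION}
There is $\rho>0$ such that, for large $d$, the projections to $M$ of any two distinct necks counted by $\cN_K(t)$ are more than $\rho$ apart.
\end{lemma}

\begin{proof}
Otherwise there are such necks $(x_d,[\xi_d])\neq(x'_d,[\xi'_d])$ with $d\to\infty$ and $\dist(x_d,x'_d)\to0$. Use the coordinates at the first one. Along a subsequence, $F_{x_d}$ converges on $B_1$ to a map $F$ with $F(0)=0$ and $DF_1(0)=0$, whose matrix (\ref{JETS}) is invertible. Any limit of the $\xi'_d$ annihilates $DF(0)$, which has rank $r-1$. So both necks tend to the origin of $(z,\zeta)$-space. The maps $\partial S-S\,\partial\Phi$ converge in $C^1$ to a map whose derivative at the origin is invertible. They are thus injective on a fixed neighborhood of the origin, a contradiction.
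\end{proof}

\begin{proposition}\label{PROP:POISSON}
As $d\to\infty$, $\cN(t)$ converges in law to a Poisson variable with mean $\mu t^4$.
\end{proposition}

\begin{proof}
Fix $l\geq1$. Let $U\subset Y^l$ be the set of tuples $\bm y=(y_1,\dots,y_l)$ whose projections to $M$ are more than $\rho$ apart. Let $p_{\bm y}$ be the joint density of the values $\cS(y_i)$ and the derivatives $\nabla\cS(y_i)$.

We claim that $p_{\bm y}$ exists and is bounded, uniformly for $\bm y\in U$ and large $d$. Given any sequence of tuples with $d\to\infty$, pass to a subsequence along which the projections form clusters of bounded diameter that move apart. Lemma \ref{LEM:UNIV} then gives a block-diagonal limiting covariance matrix. Each block is the covariance matrix of linearly independent combinations of values and first derivatives of $\ff$ at distinct points. It is positive definite, because a polynomial can have arbitrary values and first derivatives at finitely many points. This proves the claim.

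Apply (\ref{KR}) to $V(\bm y)=(\nabla\cS(y_1),\dots,\nabla\cS(y_l))$. At a neck, the derivative of $\nabla\cS$ is the real-linear map $v\mapsto\cH v-\cS\bar v$. At a neck counted by $\cN_K(t)$ we have $\cS=\eps^2u$ with $|u|\leq C$, so the real Jacobian is $|\det\cH|^2+O(\eps^2)\neq0$. Condition also on the values $\cS(y_i)=\eps^2u_i$. By Lemma \ref{LEM:SEPARATION}, the $l$-th factorial moment of $\cN_K(t)$ equals $\eps^{4l}\int_UI_d(\bm y)\,d\bm y$, where
\begin{equation*}
I_d(\bm y):=\int_{\C^l}p_{\bm y}(\eps^2\bm u,0)\,E\Big[\prod_{i=1}^l\big(|\det\cH(y_i)|^2+O(\eps^2)\big)\chi_i\ \Big|\ \cS(y_i)=\eps^2u_i,\ \nabla\cS(y_i)=0\mbox{ for all }i\Big]\,d\bm u .
\end{equation*}
Here $\chi_i$ is the indicator of the event that $y_i$ is $K$-regular and $|u_i|\leq t^2\cL_{Q(y_i)}^{-2}$. The integrand is bounded and vanishes outside a fixed bounded set of $\bm u$, so $I_d\leq C$.

Now fix $\bm y\in Y^l$ with distinct projections to $M$. Their rescaled distances tend to infinity. By Lemma \ref{LEM:UNIV}, $p_{\bm y}(\eps^2\bm u,0)\to\pi^{-(N+1)l}$. By the same lemma and Gaussian regression, the conditional law of the $l$ local systems tends to that of independent copies of $\ff$, each conditioned on $\ff(0)=0$ and $Df_1(0)=0$. Write $E_0$ for expectation under this conditioning. For all but countably many $K$ and almost all $\bm u$, the discontinuities of the $\chi_i$ have limiting probability zero. For such $K$ we conclude that $I_d(\bm y)\to(\iota_Kt^4)^l$, where
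\begin{equation*}
\iota_K:=\pi^{-N}E_0\big[\,|\det\cH|^2\cL_Q^{-4}\,;\ \mbox{the origin is $K$-regular}\,\big].
\end{equation*}
The measure $\eps^4\,dy$ on $Y$ does not depend on $d$. Its total mass is
\begin{equation*}
m_Y:=\frac{\pi^n\deg M}{n!}\cdot\frac{\pi^{n-2}}{(n-2)!}.
\end{equation*}
By dominated convergence, the $l$-th factorial moment tends to $(m_Y\iota_Kt^4)^l$ for every $l$. Hence $\cN_K(t)$ converges in law to a Poisson variable with mean $m_Y\iota_Kt^4$.

Finally let $K\to\infty$. By Lemma \ref{LEM:THIN}, $\limsup_d\Pr(\cN(t)\neq\cN_K(t))\to0$. The conditioning in $E_0$ does not affect $H$ or $G$. So monotone convergence and Proposition \ref{PROP:BETA} of Appendix \ref{APP:BETA} give
\begin{equation*}
m_Y\iota_K\longrightarrow\frac{\deg M}{n!\,(n-2)!}\cdot\frac{n!\,(n+1)!}2\,\beta=\mu .\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:SYSTOLE}]
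Combine Lemma \ref{LEM:THIN} with Propositions \ref{PROP:REDUCTION} and \ref{PROP:POISSON}. For $0<\delta<t$, every limit point of $\Pr(\syst(Z)>t\eps)$ lies between
\begin{equation*}
e^{-\mu(t+\delta)^4}\qquad\mbox{and}\qquad e^{-\mu(t-\delta)^4}+1-e^{-\mu\delta^4}.
\end{equation*}
Let $\delta\to0$. The rescaled length $t\eps$ is the length $t\,d^{-(n+2)/4}$ in the original metric.
\end{proof}

\appendix

\section{Proof of Lemma \ref{LEM:CONN}}\label{APP:CONN}

Let $Z:=F^{-1}(0)$, which is smooth by (\ref{CONN_HYP}). Consider the function
\begin{equation*}
u(z):=|F(z)|\,e^{-|z-a|^2/4},\qquad|a|\leq1/t .
\end{equation*}
Only half of the Gaussian weight is used. This is enough for Bott's bound on the Morse index, and the growth that remains will confine the gradient flow. Changing $a$ adds an affine function to $\log u$. By Sard's theorem, we can choose $a$ so that all critical points of $u$ outside $Z$ are non-degenerate.

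{\em Step 1: These critical points have index at least two.} At a point $z\notin Z$, the Levi form of $\log|F|$ vanishes on the complex subspace $W:=\{v:DF(z)v\in\C F(z)\}$, which has dimension at least $n-r+1\geq2$. So the Levi form of $\log u$ is negative definite on $W$. If the real Hessian $\mathcal Q$ of $\log u$ had index at most one, it would be non-negative on a real hyperplane. That hyperplane contains a complex hyperplane, and therefore contains $v$ and $iv$ for some non-zero $v\in W$. This contradicts $\mathcal Q(v)+\mathcal Q(iv)<0$.

{\em Step 2: The flow is confined.} On $B_{4t}$ we have $\big||z-a|^2-|z|^2\big|\leq9$. Thus (\ref{CONN_HYP}) gives $u\leq u_0:=Ce^{t+t^2/4}$ on $B_t$. At a point of the shell $2t\leq|z|\leq3t$ where $0<u\leq u_0$, it gives
\begin{equation*}
|\nabla u|\geq\big(\sigma(DF)-2t|F|\big)e^{-|z-a|^2/4}\geq ce^{-t+t^2}-(2t+1)u_0\geq2u_0 ,
\end{equation*}
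provided $t$ is large. A trajectory of the smooth vector field $-\nabla(u^2)$ that starts in $B_t$ therefore has total length at most $1/2$ inside the shell. It remains in the compact ball $\mathcal B:=\overline{B_{2t+1}}$ for all positive time.

{\em Step 3: Conclusion.} Split the components of $Z\cap B_{3t}$ in any way into two families, with unions $Z_1$ and $Z_2$. The compact sets $Z_j\cap\mathcal B$ have disjoint open neighborhoods $U_j$, where we take $U_j$ empty if $Z_j\cap\mathcal B$ is empty. Choose $\delta>0$ with $\mathcal B\cap\{u<\delta\}\subset U_1\cup U_2$. Let $\Omega_j$ be the set of points of $B_t$ whose trajectory enters $U_j\cap\{u<\delta\}$. Such a trajectory never leaves this set. Hence $\Omega_1$ and $\Omega_2$ are open and disjoint, and $Z_j\cap B_t\subset\Omega_j$.

Every other trajectory from $B_t$ stays in the compact set $\mathcal B\cap\{u\geq\delta\}$, and converges to one of the finitely many critical points in it. By Step 1, their stable manifolds have real codimension at least two. So $\Omega_1\cup\Omega_2$ is the complement in $B_t$ of a relatively closed set of Hausdorff dimension at most $2n-2$. It is therefore non-empty and connected. The first property shows that $Z$ meets $\mathcal B\subset B_{3t}$. The second shows that $Z_1$ and $Z_2$ cannot both meet $B_t$. \qed

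\section{Calculation of the Constant $\beta$}\label{APP:BETA}

\begin{proposition}\label{PROP:BETA}
Let $r=n-1$, and form $\cH$ and $Q$ from the system {\rm(\ref{GAF})} as in {\rm(\ref{JETS})}. Then
\begin{equation*}
E\big[\,|\det\cH|^2\cL_Q^{-4}\big]=\frac{n!\,(n+1)!}2\,\beta .
\end{equation*}
\end{proposition}

\begin{proof}
The matrix $G$ has size $(n-2)\times n$ and independent standard complex Gaussian entries. By the Gram--Schmidt process, $\det(GG^*)$ is a product of independent Gamma variables with parameters $3,\dots,n$. Hence
\begin{equation}\label{WISHART}
E\det(GG^*)^2=\prod_{j=3}^nj(j+1)=\frac{n!\,(n+1)!}{12}.
\end{equation}
The symmetric matrix $H$ is independent of $G$, and its density is proportional to $\exp(-\frac12{\rm tr}\,HH^*)$. By unitary invariance, given $G$, the form $Q$ is a symmetric $2\times2$ matrix with a density of the same kind. The Takagi factorization has Jacobian proportional to $\sigma_1\sigma_2|\sigma_1^2-\sigma_2^2|$; see \cite[Chapter 3]{Hua}. Write $\sigma_1^2=x(1+v)$ and $\sigma_2^2=x(1-v)$, with $x>0$ and $0<v<1$. Then $(x,v)$ has the probability density $x^2e^{-x}v$.

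Let $P(v):=\cL\big((1+v)^{1/4},(1-v)^{1/4}\big)$. The perimeter is homogeneous of degree one, so
\begin{equation*}
\cL_Q^{-4}=\frac{x(1-v^2)}{4P(v)^4},\qquad\mbox{while}\qquad\sigma_1^2\sigma_2^2=x^2(1-v^2).
\end{equation*}
Therefore, by (\ref{BETA}),
\begin{equation*}
E\big[\sigma_1^2\sigma_2^2\,\cL_Q^{-4}\big]=\frac14\int_0^\infty x^5e^{-x}\,dx\int_0^1\frac{v(1-v^2)^2}{P(v)^4}\,dv=6\beta .
\end{equation*}
Combining this with (\ref{DET}) and (\ref{WISHART}) completes the proof.
\end{proof}

\end{document}
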